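# Fundamental groups of quotients of a product of spheres with positive Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the fundamental groups of closed manifolds of positive Ricci curvature whose universal cover is one fixed smooth manifold. We show the following.

- For each $r$ there is a product of $r+1$ spheres $X_r$ such that every finitely generated torsion-free nilpotent group of Hirsch length $r$ has a cofinal family of finite quotients acting freely on $X_r$. Each quotient preserves a metric of positive Ricci curvature.
- Uniform virtual abelianness under positive Ricci curvature therefore fails even when the universal cover is a fixed product of spheres. The same is true for any prescribed nilpotency class or derived length.
- The diffeomorphism group of a simply connected closed manifold need not have the Jordan property. In the Csikós–Pyber–Szabó theorem on finite transformation groups, no universal bound can be placed on the nilpotency class.
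- A finitely generated residually finite group has a cofinal family of finite quotients acting effectively on a single closed manifold if and only if it is virtually nilpotent.

The main tools are the profinite homotopy theory of nilmanifolds, the homotopy automorphisms of lens spaces, and the removal of handles from weighted manifolds.

## 1 Introduction

A closed manifold of positive Ricci curvature has finite fundamental group. Kapovitch–Wilking showed that this group has a nilpotent subgroup whose index is bounded in terms of the dimension [KW]. Fukaya–Yamaguchi had conjectured that under non-negative sectional curvature one can find an abelian subgroup of bounded index [FY]. Santos-Rodríguez and Zamora formulated the conjecture for $RCD^*$ spaces and proved it when the universal covers do not collapse [SZ]. Without that hypothesis it is false, by examples of Bruè–Naber–Semola [BNS].

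Non-collapsing is a geometric restriction on the universal cover. Non-negative sectional curvature imposes a topological one, through Gromov's Betti number theorem [Gr]. In the examples of [BNS] the universal cover changes with the group. It is natural to ask whether topological control of the universal cover forces uniform virtual abelianness. We show that fixing its diffeomorphism type does not.

### 1.1 Fundamental groups with a fixed universal cover

A family of finite quotients $\Lambda/\Lambda_i$ of a group $\Lambda$ is *cofinal* if every finite index subgroup of $\Lambda$ contains some $\Lambda_i$.

**Theorem 1.** *For each $r\ge1$ there is a product of $r+1$ spheres $X_r$, each of dimension at least $3$, with the following property. Every finitely generated torsion-free nilpotent group of Hirsch length $r$ has a cofinal family of finite quotients, each of which acts smoothly and freely on $X_r$ and preserves a metric of positive Ricci curvature.*

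Applying this to free nilpotent groups shows that, for a suitable $r=r(k,c)$, every finite nilpotent group with $k$ generators and class at most $c$ is a quotient of a group acting in this way on $X_r$.

**Theorem 2.** *For each $c\geq 1$ there is a product of spheres $X$ with the following property. For every prime $p$ and every $C>0$ there is a closed manifold $M$ such that*

- *$M$ has positive Ricci curvature and its universal cover is diffeomorphic to $X$,*
- *$\pi_1(M)$ is a $p$-group in which every subgroup of index $\le C$ has derived length, and hence nilpotency class, greater than $c$.*

The manifold $X$ itself carries a metric of non-negative sectional curvature. So no restriction on the topology of the universal cover alone, including Bott's ellipticity conjecture, can imply the Fukaya–Yamaguchi conjecture. Bounds on the Betti numbers of all intermediate covers are also insufficient (Remark 16).

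### 1.2 Finite transformation groups

A group has the *Jordan property* if its finite subgroups contain abelian subgroups of bounded index. Ghys conjectured that diffeomorphism groups of closed manifolds have this property. Csikós–Pyber–Szabó showed that it fails for $T^2\times S^2$ [CPS1], and later proved the conjecture with "nilpotent" in place of "abelian" [CPS2]. Nilpotency class two is enough for smooth actions in dimension four [MSC] and for birational automorphism groups [Gu]. We refer to [Mu] for a survey.

As far as we know, no simply connected closed manifold was known to fail the Jordan property, and no closed manifold was known to require class greater than two. Theorem 2 gives simply connected examples that require arbitrarily large class. Combined with known restrictions, Theorem 1 gives a characterization.

**Theorem 3.** *For a finitely generated residually finite group $\Lambda$, the following are equivalent.*

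1. *$\Lambda$ is virtually nilpotent.*
2. *There are a simply connected closed manifold $X$ and a cofinal family of finite quotients of $\Lambda$, each acting freely on $X$ and preserving a metric of positive Ricci curvature.*
3. *For some $N$, the members of a cofinal family of finite quotients of $\Lambda$ are fundamental groups of compact $RCD^*(0,N)$ spaces.*
4. *The members of a cofinal family of finite quotients of $\Lambda$ act effectively by homeomorphisms on one closed connected manifold.*

### 1.3 Previously known results

We use the next two theorems only in the proof of Theorem 3.

**Theorem 4** (Kapovitch–Wilking [KW], Deng–Santos-Rodríguez–Zamora–Zhao [DSZZ]). *The fundamental group of a compact $RCD^*(0,N)$ space has a nilpotent subgroup of class $\le N$ and index $\le C(N)$.*

**Theorem 5** (Csikós–Pyber–Szabó [CPS2]). *Every finite group of homeomorphisms of a closed manifold $X$ has a nilpotent subgroup of index $\le C(X)$.*

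Iterated spherical fibrations are a standard source of free actions on products of spheres; see Adem–Smith [AS] and Ünlü–Yalçın [UY]. In those constructions the dimensions depend on the group.

Kapovitch–Petrunin–Tuschmann studied towers of bundles that are homotopically trivial over the $1$-skeleton and whose fibers are circles or fixed simply connected manifolds. They proved that torsion in the fundamental group is central up to bounded index [KPT]. Our examples come from towers whose fibers are lens spaces with fixed universal covers.

Our curvature construction builds on the surgery of Sha–Yang [SY] and on the use of a warped two-sphere by Hupp–Naber–Wang [HNW]. Surgery for weighted Ricci curvature is studied in [RT].

### 1.4 Open problems

The Fukaya–Yamaguchi conjecture for sectional curvature is not settled here. We also obtain only cofinal families of groups, which leaves the following question.

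**Question 6.** Given $r$, is there one closed manifold on which every finite group having a central series with $r$ cyclic factors acts freely?

We have not tried to minimize the dimension of $X_r$.

### 1.5 Overview

Section 2 collects the topological background.

In Section 3 we build the actions up to homotopy. A central extension of nilpotent groups gives a bundle of lens spaces over a nilmanifold. In low degrees, the space of homotopy automorphisms of a lens space has finite homotopy groups. Hence, in those degrees, the bundle is pulled back from the classifying space of a finite quotient. This lets us move it to a base whose universal cover is a product of spheres.

In Section 4 we thicken the resulting complexes and construct the metrics. In Section 5 we prove Theorems 1, 2 and 3.

## 2 Preamble

### 2.1 Finite quotients of nilpotent groups

We write $BG$ for the classifying space of $G$. Finitely generated nilpotent groups are *good* in the sense of Serre [Se, Chapter I, §2.6]. In particular, for such a group $\Lambda$ and a finite abelian group $A$, the map

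$$\varinjlim_G H^i(G;A)\longrightarrow H^i(\Lambda;A)\tag{1}$$

is an isomorphism for all $i$, where $G$ ranges over the finite quotients of $\Lambda$. The following consequence is standard in profinite homotopy theory [AM].

**Lemma 7.** *Let $\Lambda$ be finitely generated and nilpotent. Let $T$ be a simply connected space whose homotopy groups are finite and vanish above some degree $d$. Then every map $f:B\Lambda\to T$ factors up to homotopy through $BG$ for some finite quotient $G$ of $\Lambda$.*

*Proof.* We use induction on $d$, the case $d=1$ being trivial. Write $T\to T'$ as a principal fibration with fiber $K(A,d)$ and invariant $k\in H^{d+1}(T';A)$. By induction and homotopy lifting, we may assume that $f$ is a lift of $g'\circ q$, where $q:B\Lambda\to BG$ and $g':BG\to T'$.

The class $g'^*k$ pulls back to zero on $B\Lambda$. By (1), it vanishes after we replace $G$ by a larger finite quotient. Then $g'$ has a lift $g:BG\to T$.

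The lifts $f$ and $g\circ q$ differ by a class in $H^d(\Lambda;A)$. After enlarging $G$ again, this class comes from $H^d(G;A)$. Modifying $g$ by it gives $f\simeq g\circ q$. ∎

### 2.2 Fibrations with lens space fibers

Let $a\ge3$ be odd, and let $L=S^a/\mathbb Z_n$, where $\mathbb Z_n$ acts by complex scalars. Let $\mathrm{Aut}_0(L)$ be the monoid of self-maps of $L$ homotopic to the identity, and put $\mathbf B=B\mathrm{Aut}_0(L)$. This space is simply connected and carries a universal fibration with fiber $L$.

**Lemma 8.** *The group $\pi_i(\mathbf B)$ is finite for $i\le a$.*

*Proof.* We must show that $\pi_j(\mathrm{Aut}_0(L))$ is finite for $1\le j\le a-1$. The group $\pi_1(L)$ acts trivially on all homotopy groups of $L$. By obstruction theory over the skeleta of $L$, it is enough to show that the groups $H^s(L;\pi_{s+j}(L))$ are finite.

Since $a$ is odd, $\pi_t(L)$ is finite for $t\neq a$. The remaining group is $H^{a-j}(L;\mathbb Z)$, which is finite because $0<a-j<a$. ∎

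The fiberwise first Postnikov stage of the universal fibration has fiber $K(\mathbb Z_n,1)$ and a simply connected base. It is therefore principal, classified by a class

$$\kappa\in H^2(\mathbf B;\mathbb Z_n).$$

Naturality gives the following.

**Remark 9.** Let $B$ be a connected complex and $f:B\to\mathbf B$ a map. Suppose $f^*\kappa$ is the pullback of a class $e\in H^2(\pi_1(B);\mathbb Z_n)$. Then the fundamental group of the total space of the induced fibration is the central extension of $\pi_1(B)$ by $\mathbb Z_n$ with class $e$.

If $B$ is a finite complex, this total space is homotopy equivalent to a finite complex of dimension $\le\dim B+a$. One builds it by attaching a copy of $D^i\times L$ for each $i$-cell of $B$.

### 2.3 Handles and thickenings

**Theorem 10** (Wall [Wa]). *Let $C$ be a compact connected cobordism of dimension $\ge6$ such that $(C,\partial_-C)$ is $2$-connected. Then $C$ is obtained from a collar of $\partial_-C$ by attaching handles of index $\geq3$.*

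Let $Y$ be a finite connected complex of dimension $\le d$, and let $m\ge 2d+3$. By an *$m$-thickening* of $Y$ we mean a compact stably parallelizable smooth $m$-manifold $W\simeq Y$ that is a regular neighborhood of a complex of dimension $\le d$. By general position, $\pi_1(\partial W)\cong\pi_1(W)$.

**Lemma 11.** *Let $W$ be an $m$-thickening of $Y$. Assume that $\pi_1(Y)$ is finite and that $\tilde Y$ is homotopy equivalent to a simply connected product of spheres $\Pi$ of dimension $d$. Then $\tilde W$ is diffeomorphic to $\Pi\times D^{m-d}$.*

*Proof.* Represent the homotopy equivalence $\Pi\to\tilde W$ by an embedding into the interior. Its normal bundle is stably trivial and has rank greater than $d$, so it is trivial. The complement of a tubular neighborhood is a simply connected $h$-cobordism, hence a product. ∎

## 3 Towers of lens spaces

Put $a_1=3$ and $d_r=a_1+\dots+a_r$, and let $a_{r+1}$ be the least odd integer $\ge d_r$. Set

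$$\Pi_r=S^{a_1}\times\dots\times S^{a_r}.$$

For example, $\Pi_3=S^3\times S^3\times S^7$.

**Theorem 12.** *Let $\Lambda$ be a finitely generated torsion-free nilpotent group of Hirsch length $r\geq1$, and let $H\le\Lambda$ have finite index. Then there are a finite connected complex $Y$ of dimension $\le d_r$ and an epimorphism $\Lambda\to\pi_1(Y)$ such that*

- *$\pi_1(Y)$ is finite and the kernel of the epimorphism lies in $H$,*
- *$\tilde Y$ is homotopy equivalent to $\Pi_r$.*

*Proof.* We use induction on $r$. For $r=1$, take a three-dimensional lens space.

Let $r\ge2$, and put $d=d_{r-1}$ and $a=a_r$, so that $a\ge d\geq 3$. We may assume that $H$ is normal. Choose a central element $z$ such that $\bar\Lambda=\Lambda/\langle z\rangle$ is torsion-free of Hirsch length $r-1$. Choose $n\ge1$ with $z^n\in H$, and put

$$\Lambda_n=\Lambda/\langle z^n\rangle,\qquad L=S^a/\mathbb Z_n.$$

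**Step 1: a bundle over the nilmanifold.** The central extension $\Lambda\to\bar\Lambda$ corresponds to a principal circle bundle $P\to B\bar\Lambda$ with $\pi_1(P)=\Lambda$. The circle $S^1/\mathbb Z_n$ acts freely on $L$, and its orbits generate $\pi_1(L)$. Form the associated bundle

$$E=P\times_{S^1}L\longrightarrow B\bar\Lambda .$$

The inclusion of an orbit in $L$ gives a map $P\to E$. Comparing the exact homotopy sequences shows that $\pi_1(E)=\Lambda_n$.

The structure group is connected, so $E$ is classified by a map $f:B\bar\Lambda\to\mathbf B$. By Remark 9, $f^*\kappa$ is the class of the extension $\Lambda_n\to\bar\Lambda$.

**Step 2: descent to a finite quotient.** Let $\tau:\mathbf B\to\mathbf B_d$ be the Postnikov truncation that kills the homotopy groups above degree $d$. This map is $(d+1)$-connected. Hence we may regard $\kappa$ as a class on $\mathbf B_d$, and

$$\tau_*:[Z,\mathbf B]\to[Z,\mathbf B_d]\ \text{ is bijective for every complex $Z$ of dimension}\le d.\tag{2}$$

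By Lemma 8, the homotopy groups of $\mathbf B_d$ are finite. Lemma 7 gives a finite quotient $q:\bar\Lambda\to G$ and a map $g:BG\to\mathbf B_d$ with $\tau\circ f\simeq g\circ Bq$.

Let $\hat G$ be the central extension of $G$ by $\mathbb Z_n$ with class $g^*\kappa$. This class pulls back to the class of $\Lambda_n$. So there is a homomorphism

$$\hat q:\Lambda_n\to\hat G$$

that covers $q$ and is the identity on $\mathbb Z_n$. Its kernel maps injectively to $\bar\Lambda$. Put

$$K=\ker\hat q\cap\big(H/\langle z^n\rangle\big),$$

and let $\bar K$ be the image of $K$ in $\bar\Lambda$. The subgroup $\bar K$ has finite index and lies in $\ker q$.

**Step 3: the new base.** Apply the induction hypothesis to $\bar K\le\bar\Lambda$. We get a complex $Y'$ of dimension $\le d$ with $\tilde Y'\simeq\Pi_{r-1}$, and an epimorphism $q':\bar\Lambda\to\Gamma'=\pi_1(Y')$ with $\ker q'\subset\bar K$.

The map $q$ factors through $\Gamma'$, so we can form the composition

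$$Y'\longrightarrow B\Gamma'\longrightarrow BG\overset{g}{\longrightarrow}\mathbf B_d .\tag{3}$$

By (2), it lifts to a map $f':Y'\to\mathbf B$. Let $Y\to Y'$ be the induced fibration with fiber $L$. Up to homotopy, $Y$ is a finite complex of dimension $\le d+a=d_r$.

**Step 4: the fundamental group.** By Remark 9, $\pi_1(Y)$ is the fiber product $\Gamma'\times_G\hat G$. The maps $q'$ and $\hat q$ define a homomorphism $\Lambda_n\to\pi_1(Y)$. It is the identity on $\mathbb Z_n$ and maps onto $\Gamma'$, so it is surjective.

An element of its kernel lies in $\ker\hat q$ and projects into $\bar K$. Since $\ker\hat q$ injects into $\bar\Lambda$, that element lies in $K$. Thus the kernel of $\Lambda\to\pi_1(Y)$ is contained in $H$.

**Step 5: the universal cover.** The pullback of (3) to $\tilde Y'$ factors through the universal cover of $B\Gamma'$, which is contractible. By (2), the pullback of $f'$ to $\tilde Y'$ is null-homotopic as well. So $Y$ has a covering space homotopy equivalent to $\tilde Y'\times L$, and

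$$\tilde Y\simeq\Pi_{r-1}\times S^a=\Pi_r .$$

∎

The integer $n$ is fixed before the quotient $\Gamma'$ is chosen. The obstruction groups depend on $n$, but the degrees in which they are finite do not. This is why the dimensions stay fixed.

## 4 Positive Ricci curvature

For a Riemannian metric $g$ and a positive function $h$, put

$$\mathcal R(g,h)=\mathrm{Ric}_g-2\,\frac{\nabla^2h}{h}.$$

This is the horizontal Ricci tensor of the warped product $g+h^2g_{S^2}$. It is unchanged when $g$ or $h$ is multiplied by a constant.

We call a compact manifold $W$, possibly with boundary, *admissible* if it carries a pair $(g,h)$ with $\mathcal R(g,h)>0$ and $\mathrm{II}\ge0$ on $\partial W$. Here $\mathrm{II}$ is taken with respect to the outward unit normal $\nu$, so that balls are convex.

Replacing $g$ by $e^{2w}g$ changes $\mathrm{II}$ to

$$e^w\big(\mathrm{II}+(\partial_\nu w)\,g\big).\tag{4}$$

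So after a small perturbation we may always assume $\mathrm{II}>0$.

### 4.1 Circle bundles

The first lemma is a weighted version of a theorem of Gilkey–Park–Tuschmann [GPT].

**Lemma 13.** *Let $W$ be connected and admissible, and let $E\to W$ be a principal circle bundle whose real Euler class is non-zero. Then $E$ is admissible.*

*Proof.* Hodge theory for the measure $h^2d\mathrm{vol}$, with absolute boundary conditions, gives a connection form $\vartheta$ whose curvature $F\ne0$ satisfies

$$\delta(h^2F)=0,\qquad F(\nu,\cdot)=0\ \text{ on }\partial W.$$

Write $\Delta_h=\Delta+2\nabla\log h\cdot\nabla$, and let $c>0$ be the weighted average of $|F|^2/2$. Solve

$$\Delta_h\psi=|F|^2/2-c,\qquad\partial_\nu\psi=0.$$

Put $\ell=\varepsilon e^{\varepsilon^2\psi}$. Equip $E$ with the metric $g+\ell^2\vartheta^2$ and the pullback of $h$. For a vertical unit vector $V$ and a horizontal unit vector $X$, the submersion formulas give

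$$
\begin{aligned}
\mathcal R(V,V)&=-\Delta_h\ell/\ell+\ell^2|F|^2/2=c\,\varepsilon^2+O(\varepsilon^4),\\
\mathcal R(V,X)&=\pm\tfrac12\ell^{-2}h^{-2}\,\delta(\ell^3h^2F)(X)=O(\varepsilon^3),\\
\mathcal R(X,X)&=\mathcal R(g,h)(X,X)+O(\varepsilon^2).
\end{aligned}
$$

This tensor is positive definite for small $\varepsilon$. Along the boundary, $\mathrm{II}(V,V)=\partial_\nu\ell/\ell=0$ and $\mathrm{II}(V,X)=\pm\frac\ell2F(\nu,X)=0$. The horizontal part of $\mathrm{II}$ is that of $W$. ∎

### 4.2 Removing handles

**Lemma 14.** *Suppose that $W^m$ is obtained from $W'$ by attaching a handle of index $k\ge3$. If $W$ is admissible, then so is $W'$.*

*Proof.* Let $\Sigma$ be the cocore of the handle. It is a properly embedded disc of dimension $e=m-k$, and $W'$ is the complement of a tubular neighborhood of $\Sigma$, with corners rounded.

Assume $\mathrm{II}>0$. After an isotopy, $\Sigma$ meets $\partial W$ orthogonally. Choose tubular coordinates $(y,x)\in\Sigma\times D^k$ in which $\partial W$ corresponds to $\partial\Sigma\times D^k$ and $g=g_\Sigma+|dx|^2$ at $x=0$. The function $r=|x|$ satisfies

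$$|\nabla r|^2=1+O(r),\qquad\Delta r=\frac{k-1}{r}+O(1),\qquad\partial_\nu r=O(r).\tag{5}$$

**Step 1: a conformal change.** For a function $u$, put $g_1=e^{2u}g$ and $h_1=e^{-(m-2)u/2}h$. This is the time change studied in [HS]. The Hessians of $u$ cancel in the conformal change formulas, leaving

$$\mathcal R(g_1,h_1)=\mathcal R(g,h)-(\Delta_hu)\,g+2m\,du\cdot d\log h-\tfrac{m(m-2)}2\,du^2 .\tag{6}$$

Take

$$u=\alpha\log\big(1+\varepsilon\,\zeta(r)\,r^{-1/2}\big),\qquad 0<\alpha\le m^{-2},$$

where $\zeta\geq 0$ is a cutoff equal to $1$ for $r\le r_0$ and to $0$ for $r\ge2r_0$. For $r\le r_0$, put $\theta=\varepsilon/(\varepsilon+\sqrt r)$. Then

$$u'=-\frac{\alpha\theta}{2r},\qquad u''=\frac{\alpha\theta}{r^2}\Big(\frac12+\frac{1-\theta}4\Big),\qquad u''+\frac{k-1}{r}u'\le-\frac{\alpha\theta}{4r^2}.$$

By (5) and (6),

$$\mathcal R(g_1,h_1)\ge\mathcal R(g,h)+\frac{\alpha\theta}{r^2}\Big(\frac18-O(r)\Big)g\qquad\text{for }0<r\le r_0,$$

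where the error term is uniform in $\alpha$ and $\varepsilon$. Also $\partial_\nu u=O(\alpha)$ in this region.

Fix $r_0$ small. Then fix $\alpha$ small, also meeting the requirements of Step 2. Finally fix $\varepsilon$ so small that $u$ is $C^2$-small for $r\ge r_0$. On $W\setminus\Sigma$ we now have $\mathcal R(g_1,h_1)>0$, and the boundary is strictly convex by (4).

**Step 2: a model with a convex inner boundary.** Up to constant factors, blow-ups of $(g_1,h_1)$ at points of $\Sigma$ converge to

$$\Big(|x|^{-\alpha}\big(|dy|^2+|dx|^2\big),\ |x|^{(m-2)\alpha/4}\Big)\quad\text{on }\mathbb R^e\times(\mathbb R^k\setminus0).\tag{7}$$

At points of $\partial\Sigma$, the factor $\mathbb R^e$ is replaced by a half-space.

Put $\mu=\alpha/(2-\alpha)$, and let $t$ be the distance to $\{x=0\}$ in (7). Then (7) has the form

$$\big(dt^2+a(t)^2g_{S^{k-1}}+b(t)^2|dy|^2,\ h_0(t)\big),\tag{8}$$

with $a=t/(1+\mu)$, with $b$ proportional to $t^{-\mu}$, and with $h_0$ proportional to $t^{\beta_0}$, where $\beta_0=(m-2)\mu/2$.

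We keep $b$ and modify $a$ and $h_0$. Write

$$\lambda=ta'/a,\qquad\beta=th_0'/h_0,\qquad Q=(k-1)\lambda-e\mu+2\beta,$$

and let a dot denote $d/d\log t$. The tensor $t^2\mathcal R$ of (8) is diagonal. Its eigenvalues in the radial, spherical and flat directions are

$$
\begin{aligned}
&(k-1)\lambda(1-\lambda)-e\mu(1+\mu)+2\beta(1-\beta)-\dot Q,\\
&(k-2)\,t^2/a^2-\lambda(Q-1)-\dot\lambda,\\
&\mu(Q-1).
\end{aligned}\tag{9}
$$

For (7), where $(\lambda,\beta)=(1,\beta_0)$, these equal

$$\mu\big(k-2-O(\mu)\big),\qquad(k-2)\mu(1+\mu),\qquad(k-2)\mu(1+\mu).$$

They are positive when $\alpha$ is small. We also require $\beta_0\le1/4$ and $e\mu\le1/10$.

Starting at $|x|=1$ and moving toward smaller $t$, we change the parameters in two stages. Fix a small $\eta>0$.

1. Slowly raise $\lambda$ to $1+\eta$, hold it there, and slowly return it to $1$. During this stage $t/a$ increases, so (9) stays positive if $\eta$ is small. By holding $\lambda=1+\eta$ long enough, we make $t/a$ as large as we wish.
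2. Slowly move $(\lambda,\beta)$ along the segments from $(1,\beta_0)$ to $(1,3/4)$ and then to $(-\eta,3/4)$. Along this path $Q>1$, and the first expression in (9), without $\dot Q$, is positive. So the first and third eigenvalues are positive if the motion is slow enough.

The second stage takes a bounded interval of $\log t$, independent of the duration of the first. Hence the second eigenvalue is also positive if the first stage is long enough.

Stop at the end of the second stage, say at $|x|=r_*$. There $a'<0$ and $b'<0$. Thus the modified model on $\{|x|\ge r_*\}$ has $\mathcal R>0$ and a strictly convex inner boundary. It agrees with (7) for $|x|\ge1$.

**Step 3: inserting the model.** For small $\rho$, regard $t$ as the same function of $r/\rho$ that it was of $|x|$. On $\{r\ge r_*\rho\}$ in the tube, consider the pair

$$\Big(A^2\rho^2\big(dt^2+a^2g_{S^{k-1}}+b^2\rho^{-2}g_\Sigma\big),\ \ A^{-(m-2)/2}\,h(y,0)\,h_0\Big),\qquad A=\varepsilon^\alpha\rho^{-\alpha/2}.$$

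Use this pair for $r\le\rho$ and use $(g_1,h_1)$ for $r\ge2\rho$. In between, interpolate with a fixed cutoff in $r/\rho$.

As $\rho\to0$, the rescaled pairs on $\{r_*\rho\le r\le4\rho\}$ converge smoothly to the modified model, uniformly in the base point $y\in\Sigma$. Therefore, for small $\rho$, we have $\mathcal R>0$ and the inner boundary is strictly convex.

It remains to correct the part of $\partial W$ in $\{r\le2\rho\}$, which becomes totally geodesic in the limit. Let $s$ be the distance in $\Sigma$ to $\partial\Sigma$, and put

$$w=\chi(r/\rho)\,\omega(s/\rho).$$

Here $\chi\geq0$ equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. The function $\omega$ is compactly supported, with $\omega(0)=0$ and $\omega'(0)=-1$.

Multiply the metric by $e^{2\delta w}$. Choose $\delta>0$ so small that the limiting model still has $\mathcal R>0$ and a strictly convex inner boundary. We have $\partial_\nu w\geq0$ along $\partial W$, and after rescaling $\partial_\nu w$ has a positive lower bound where $r\le2\rho$. By (4), the remaining part of $\partial W$ is strictly convex once $\rho$ is small.

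The two strictly convex boundary faces meet transversally. Near their intersection, choose strictly convex defining functions for them and take a regularized maximum. This rounds the corner and keeps the boundary strictly convex. The resulting manifold is diffeomorphic to $W'$. ∎

### 4.3 Closing up

Let $W$ be a compact manifold with boundary. Let $P\geq0$ be a smooth function that vanishes exactly on $\partial W$, with $dP\ne0$ there. Define the closed manifold

$$\widehat W=\{(x,v)\in W\times\mathbb R^3:\ |v|^2=P(x)\}.$$

The possible functions $P$ form a convex set, so the diffeomorphism type of $\widehat W$ does not depend on $P$. It is the boundary of $W\times D^3$ with corners rounded.

**Lemma 15.** *If $W$ is admissible, then $\widehat W$ has a metric of positive Ricci curvature.*

*Proof.* Assume $\mathrm{II}>0$, and let $s$ be the distance to $\partial W$. Choose $s_0,c>0$ such that $s$ is smooth and $-\nabla^2s\ge c\,(g-ds^2)$ on $\{s\le s_0\}$.

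Let $\zeta$ be a non-increasing cutoff, equal to $1$ near $0$ and to $0$ from slightly before $s_0$ onward. Put

$$\chi(s)=\int_0^s\sigma^{-1/2}e^{-A\sigma}\zeta(\sigma)\,d\sigma,\qquad f=h\,\chi(s).$$

Then $f^2$ is smooth with a simple zero along $\partial W$, and $-\chi''\ge\big(A+\frac1{2s}\big)\chi'$. For large $A$, the term $A\,ds^2$ together with half of the convexity term absorbs the cross term $2\,ds\cdot d\log h$. This gives

$$-\frac{\nabla^2f}{f}\ge-\frac{\nabla^2h}{h}+\frac{\chi'}{\chi}\Big(\frac c2\,g+\frac{ds^2}{2s}\Big).$$

So $\mathcal R(g,f)>0$ in the interior of $W$. Moreover, for some $s_1,c_1>0$,

$$-\frac{\nabla^2f}{f}\ge\frac{c_1}{s}\Big(g+\frac{ds^2}{s}\Big)\qquad\text{on }\{0<s\le s_1\}.\tag{10}$$

Give $\widehat W=\{|v|=\varepsilon f(x)\}$ the metric induced from $W\times\mathbb R^3$. Put $w=(1+\varepsilon^2|\nabla f|^2)^{1/2}$. By $O(3)$-symmetry, the second fundamental form and the Ricci tensor split into spherical and horizontal parts.

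The two spherical principal curvatures equal $k_0=1/(\varepsilon fw)$. On the horizontal lift $\hat X$ of $X\in TW$, the second fundamental form is $-\varepsilon\nabla^2f(X,X)/w$. By (10), all principal curvatures are positive on $\{0<s\le s_1\}$. In that region, for $\varepsilon\le1$,

$$w^2\le1+C\varepsilon^2/s,\qquad|\hat X|^2\le C\big(|X|^2+ds(X)^2/s\big),\qquad k_0\ge\frac1{C\varepsilon}.$$

The ambient curvature is bounded independently of $\varepsilon$. The Gauss equation therefore gives Ricci curvature at least $k_0^2$ in the spherical directions, and

$$\mathrm{Ric}(\hat X,\hat X)\ge-C|\hat X|^2-\frac{2\nabla^2f(X,X)}{fw^2}\ge\Big(\frac{c_2}{s+\varepsilon^2}-C\Big)|\hat X|^2$$

for some $c_2>0$. Hence there is $s_2>0$ such that $\mathrm{Ric}\ge1$ on $\{s\le s_2\}$ for all small $\varepsilon$. At $s=0$ this follows by continuity.

On $\{s\ge s_2\}$ the metric is the warped product $(g+\varepsilon^2df^2)+\varepsilon^2f^2g_{S^2}$. As $\varepsilon\to0$, its horizontal Ricci tensor converges to $\mathcal R(g,f)>0$, and its spherical Ricci curvature tends to $+\infty$. ∎

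## 5 Proofs of the main theorems

### 5.1 Free actions on a product of spheres

We first combine Lemmas 13 and 14.

**Claim.** *For $\ell\ge0$ and $d\ge2$ there is $m_0(\ell,d)$ with the following property. Let $Y$ be a finite connected complex of dimension $\le d$ whose fundamental group $\Gamma$ is finite and has a central series with $\ell$ cyclic factors. Then $Y$ has an admissible $m$-thickening for every $m\ge m_0(\ell,d)$.*

*Proof.* We use induction on $\ell$. For every sufficiently large $m$, we first construct an admissible stably parallelizable manifold $V^m$ with $\pi_2(V)=0$, together with a map $Y\to V$ that is an isomorphism on $\pi_1$. If $\ell=0$, take $V=S^m$.

For $\ell>0$, let $Z\le\Gamma$ be the central cyclic subgroup at the bottom of the series. Embed $Z$ in $S^1$, and let $\hat\Gamma=(\Gamma\times S^1)/Z$ be the central product. Since $\hat\Gamma/\Gamma$ is a circle, $B\Gamma\to B\hat\Gamma$ is a principal circle bundle. Also $\pi_1(B\hat\Gamma)=\Gamma/Z$.

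Take a model of $B\hat\Gamma$ with finite skeleta. By induction, its $(d+1)$-skeleton has an admissible thickening $U$ of dimension $m_0(\ell-1,d+1)$. Let $E\to U$ be the induced circle bundle. The map $E\to B\Gamma$ is $(d+1)$-connected. So $\pi_1(E)=\Gamma$, $\pi_2(E)=0$, and the classifying map $Y\to B\Gamma$ lifts to $E$.

The fiber of $E$ has finite order in $\pi_1(E)$, so the real Euler class is non-zero. By Lemma 13, $E$ is admissible. It is also stably parallelizable. We take $V=E\times S^j$ for any $j\ge3$.

Now let $m\ge2d+3$. Replace $Y$ by a homotopy equivalent simplicial complex of dimension $\le d$, and homotope the map $Y\to V$ to an embedding in the interior. Let $W$ be a regular neighborhood of the image, and let $C=V\setminus\operatorname{int}W$.

By general position, $\partial W$, $W$, $C$ and $V$ all have fundamental group $\Gamma$. The pair $(V,W)$ is $2$-connected. Excision in the universal covers and the Hurewicz theorem show that $(C,\partial W)$ is $2$-connected too.

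By Theorem 10, $V$ is obtained from $W$ by attaching handles of index $\ge3$. We remove them in reverse order using Lemma 14, and conclude that $W$ is admissible.

The number of handles affects neither the dimension nor the conclusion. The dimension bounds used depend only on $\ell$ and $d$. ∎

**Proof of Theorem 1.** Put $m=m_0(r,d_r)$ and

$$X_r=\Pi_r\times S^{m-d_r+2}.$$

Given $\Lambda$ and a finite index subgroup $H$, let $Y$ be the complex from Theorem 12. The group $\Gamma=\pi_1(Y)$ is a finite quotient of $\Lambda$ by a subgroup of $H$. Like $\Lambda$, it has a central series with $r$ cyclic factors.

By the Claim, $Y$ has an admissible $m$-thickening $W$. By Lemma 15, $M=\widehat W$ has positive Ricci curvature.

Apply the construction of Section 4.3 to $\tilde W$, using the lifted defining function. The result is a regular covering of $M$ with group $\Gamma$. By Lemma 11, $\tilde W\cong\Pi_r\times D^{m-d_r}$. Using instead the defining function $1-|y|^2$ on the disc, we see that this covering is diffeomorphic to $X_r$.

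Thus $\Gamma$ acts freely on $X_r$ and preserves the lifted metric. Since $H$ was arbitrary, the quotients obtained in this way form a cofinal family. ∎

**Remark 16.** Every connected cover of $Y$ is an iterated fibration whose fibers are lens spaces or spheres of dimensions $a_1,\dots,a_r$. It therefore has the homotopy type of a complex with at most $\prod_j(a_j+1)$ cells. The corresponding cover of $M$ bounds an oriented manifold of this homotopy type. By Lefschetz duality, its total Betti number over any field is at most $2\prod_j(a_j+1)$.

### 5.2 Nilpotency class and derived length

**Proof of Theorem 2.** Let $\Lambda$ be a group of integer unitriangular matrices of derived length greater than $c$. Let $r$ be its Hirsch length, and put $X=X_r$.

Given $C$, let $\Lambda_0$ be the intersection of all subgroups of $\Lambda$ of index $\le C$. It has finite index, so it has the same Malcev completion as $\Lambda$, and hence the same derived length. Choose $\gamma\ne1$ in its $c$-th derived subgroup.

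Reduction modulo a large power of $p$ gives a normal subgroup $H$ of $p$-power index with $\gamma\notin H$. By Theorem 1, there is a finite quotient $\Gamma$ of $\Lambda$ that surjects onto $\Lambda/H$ and acts freely on $X$, preserving a metric of positive Ricci curvature.

The Sylow $p$-subgroup $\Gamma_p$ is a direct factor of $\Gamma$. So it is also a quotient of $\Lambda$, and $\gamma$ has non-trivial image in it. Every subgroup of $\Gamma_p$ of index $\le C$ contains the image of $\Lambda_0$, and therefore has derived length greater than $c$. Take $M=X/\Gamma_p$. ∎

### 5.3 Virtually nilpotent groups

**Proof of Theorem 3.** *(1) implies (2).* Let $\Lambda_0\triangleleft\Lambda$ be torsion-free and nilpotent, of finite index $k$. Embed $\Lambda/\Lambda_0$ in $SU(k+1)$. If $\Lambda_0$ is trivial, left translation on $SU(k+1)$ proves the assertion.

Otherwise, let $r$ be the Hirsch length of $\Lambda_0$, and let $H\le\Lambda$ have finite index. Theorem 1 gives a finite index subgroup $\Lambda_1\triangleleft\Lambda_0$, contained in $H$, such that $\Lambda_0/\Lambda_1$ acts freely and isometrically on $X_r$ for a metric of positive Ricci curvature.

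The space of $\Lambda_0$-equivariant maps $\Lambda\to X_r$ is a copy of $X_r^k$, on which $\Lambda$ acts preserving the product metric. Let $\Lambda$ act diagonally on

$$X=X_r^k\times SU(k+1).$$

An element with a fixed point lies in $\Lambda_0$, by the last factor. It then lies in every conjugate of $\Lambda_1$, by the other factors. The intersection $\Lambda'$ of these conjugates acts trivially. So the finite group $\Lambda/\Lambda'$ acts freely and isometrically on $X$, and $\Lambda'\subset H$.

*(2) implies (3) and (4).* This is immediate.

*(3) implies (1).* Let $C$ be the constant of Theorem 4, and let $\Lambda_0$ be the intersection of all subgroups of index $\le C$. Its image in each member of the cofinal family is nilpotent of class $\le N$. By residual finiteness, so is $\Lambda_0$.

*(4) implies (1).* Define $\Lambda_0$ in the same way, using the constant of Theorem 5. By cofinality, every finite quotient of a finite index subgroup of $\Lambda_0$ is nilpotent.

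By Mann–Su [MSu], the elementary abelian groups acting effectively on the given manifold have bounded rank. In a finite $p$-group, a bound on the ranks of the elementary abelian subgroups bounds the number of generators of every subgroup, independently of $p$. Hence all subgroups of all finite quotients of $\Lambda_0$ are generated by a bounded number of elements.

Mann–Segal proved that a finitely generated residually finite group with this property is virtually solvable [MSe]. Robinson proved that a finitely generated solvable group is nilpotent if all its finite quotients are nilpotent [Ro]. Applying this to a solvable finite index subgroup of $\Lambda_0$ finishes the proof. ∎
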